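\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\ph}{\varphi}\newcommand{\mup}{\mu_{p^\infty}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Fix}{Fix}\DeclareMathOperator{\Frob}{Frob}
\newtheorem{thm}{Theorem}[section]\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Homomorphisms between arithmetic fundamental groups and $p$-adic regulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a relative Hom-form of Grothendieck's anabelian conjecture for arithmetic curves. Let $N$ have at least two prime divisors. Every continuous homomorphism between the fundamental groups of two arithmetic curves over $\Z[1/N]$ which commutes with the projections to $\pi_1(\Spec\Z[1/N])$ comes from a unique morphism of the curves. This is unconditional, and the homomorphism is not assumed to be open or to respect decomposition subgroups. Under the weak $p$-adic Schanuel conjecture one invertible prime suffices, and for open homomorphisms the projection can be replaced by the cyclotomic character and a single Kummer class. The proofs compare $p$-adic regulator matrices along multiple $\Z_p$-extensions.
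\end{abstract}
\maketitle

\section{Introduction}

An \emph{arithmetic curve} is a scheme $\Spec\mathcal O_{F,T}$, where $F$ is a number field and $T$ is a finite set of primes including the archimedean ones. Its fundamental group is the Galois group $G_{F,T}$ of the maximal extension $F_T/F$ unramified outside $T$. We ask which homomorphisms into this group come from geometry. If $K$ is a number field with absolute Galois group $G_K$, call $\ph\colon G_K\to G_{F,T}$ \emph{geometric} if there is a field embedding $\iota\colon F_T\to\Qb$ with
\[ \gamma\circ\iota=\iota\circ\ph(\gamma)\qquad\text{for all }\gamma\in G_K. \]

Grothendieck \cite{Gro} predicted that morphisms into an anabelian scheme are the same as homomorphisms of fundamental groups lying over the fundamental group of the base. Our main result establishes this for arithmetic curves over the base $\Z[1/N]$.

\begin{thm}\label{thm:main}
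Let $B=\Spec\Z[1/N]$, where $N$ has at least two prime divisors. Let $Y$ be an arithmetic curve over $B$. Let $X$ be an arithmetic curve over $B$ or, more generally, a connected normal scheme, flat and of finite type over $B$. Then the natural map
\[ \Hom(X,Y)\longrightarrow \Hom_{\pi_1(B)}\bigl(\pi_1(X),\pi_1(Y)\bigr)/\text{conjugation by }\pi_1(Y) \]
is bijective.
\end{thm}

On the right we take \emph{all} continuous homomorphisms which commute, up to conjugation, with the projections to $\pi_1(B)$. The theorem is a formal statement about coverings only when $Y\to B$ is finite \'etale. Here $F$ may ramify anywhere and $T$ may contain arbitrary further primes.

Much less compatibility is needed if one grants the weak $p$-adic Schanuel conjecture (\cite{CM} Conjecture 3.10):
\begin{itemize}
\item[(WS)] $p$-adic logarithms of algebraic numbers which are linearly independent over $\Q$ are algebraically independent.
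\end{itemize}
According to \cite{Bl}, OpenAI announced a proof of the $p$-adic Schanuel conjecture, which contains (WS), in December 2026. We have not examined that proof and keep (WS) as a hypothesis. Let $\chi$ be the $p$-adic cyclotomic character.

\begin{thm}\label{thm:ws}
Assume (WS) for a prime $p$ which is invertible in $\mathcal O_{F,T}$. An open homomorphism $\ph\colon G_K\to G_{F,T}$ is geometric in each of the following cases:
\begin{itemize}
\item[(i)] $\ph$ maps every decomposition subgroup over $p$ into the decomposition subgroup of some non-archimedean prime over $T$;
\item[(ii)] $\ph$ is compatible with the actions on $\Q(\mup,p^{1/p^\infty})$;
\item[(iii)] $\chi\circ\ph=\chi$, and there are no subfields $K_0\subsetneq K_1\subseteq K$ with $K_1/K_0$ cyclic of degree dividing $\sharp\mu(\Q_p)$;
\item[(iv)] $\chi\circ\ph=\chi$, and $\ph$ comes from an injection of $G_{K,S}$ for a finite set $S$ containing the primes over $p\infty$.
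\end{itemize}
Moreover, Theorem \ref{thm:main} then holds for $N=p$.
\end{thm}

The condition on $K$ in (iii) holds, for example, if $K$ has degree $n\geq3$ and its normal closure has Galois group $S_n$. A geometric isomorphism matches the decomposition subgroups of all primes and preserves norms. Thus we obtain the local correspondence on the curve in the sense of Ivanov \cite{Iv2}.

\begin{cor}
The decomposition subgroups and norms of all closed points of an arithmetic curve over $B$ are determined by its fundamental group together with the projection to $\pi_1(B)$. Under (WS), if just $p$ is invertible on the curve, they are determined by the fundamental group together with $\chi$.
\end{cor}

Ivanov obtains this correspondence for isomorphisms, assuming the generalized Riemann hypothesis, a correspondence at the boundary, equality of the products $h\cdot\mathrm{Reg}$ in all covers, and further unknown properties of the groups. Over fields, the anabelian conjecture for hyperbolic curves is due to Tamagawa \cite{Ta} and Mochizuki \cite{Mo}. The Neukirch--Uchida theorem on isomorphisms was extended to large infinite sets of ramified primes in \cite{Iv3}, \cite{Sh1}, \cite{Sh2}. For open homomorphisms with \emph{unrestricted} ramification, Uchida \cite{Uc} proved geometricity under a condition on decomposition subgroups, Hoshi \cite{Ho} under compatibility with the cyclotomic character, and \cite{OAI} in general. These results rely on infinitely many primes being visible in the target group, which is what fails for an arithmetic curve.

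Our idea is to let a character vary in place of a prime. A finite order character $\xi$ of $G_{F,T}$ gives two matrices of $p$-adic logarithms of units, one over $F$ and one over $K$. If $\ph$ is not geometric, then for suitable $\xi$ their entries are independent. On the other hand, $\ph$ forces relations between their kernels. In Theorem \ref{thm:main} the units alone may lead exactly to the borderline case of the Waldschmidt--Roy rank bound, and one Frobenius element supplies the extra row which gives a contradiction. In Theorem \ref{thm:ws} the relations involve unknown $p$-adic numbers. We show that along a $\Z_p^d$-tower there are far fewer of these than there are characters.

Several tools are borrowed. The use of Brauer groups goes back to Neukirch, and divisible coefficients are used to remove the class group in \cite{Iv1}. The faithful Galois action on $\Z_p$-extensions appears in \cite{Sh2}. The proof in \cite{OAI} also enlarges the domain of $\ph$, applies a rank theorem for logarithms, and ends by comparing additive characters. For regulator matrices of Artin representations and their expected genericity see \cite{Ma} and \cite{CM}.

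We do not prove the absolute Hom-form, in which no compatibility is imposed. Nor do we know whether $\chi\circ\ph=\chi$ alone suffices for every $K$.

\subsection*{Notation}
Homomorphisms are continuous and primes are non-archimedean. We fix $p$ and an embedding $\Qb\subseteq C:=\Qb_p$. For a number field $L\subseteq\Qb$, put $n_L=[L:\Q]$ and $\cA(L)=\Hom(G_L,\Q_p)$. Class field theory gives
\begin{equation}\label{eq:rank} r_2(L)+1\leq\dim\cA(L)\leq n_L. \end{equation}
For a character $\psi$ we write $H^1(G,\psi)$ for cohomology with coefficients in $C(\psi)$. It may be computed over a finite extension of $\Q_p$.

Throughout, $T$ contains the primes over $p$, and $\Omega=F_T$, $\Pi=G_{F,T}$. The fixed field of a closed subgroup $H\subseteq\Pi$ is $F_H$. For $U\subseteq\Pi$ open, $K_U$ is the fixed field of $\ph^{-1}(U)$. Note that $\Hom(U,\Q_p)=\cA(F_U)$. The letter $w$ denotes a prime of $\Qb$, with decomposition subgroup $D_w\subseteq G_K$. The letter $x$ denotes a prime of $\Omega$ over $T$, with decomposition subgroup $D_x\subseteq\Pi$.

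When $N$ is given, $p$ divides $N$ and $T$ contains the primes over $N$. Then $\Omega_0\subseteq\Omega$ is the maximal extension of $\Q$ unramified outside $N\infty$, and $\Pi_0=\Gal(\Omega_0/\Q)$. We say that $\ph$ is \emph{over $\Pi_0$} if $\gamma$ and $\ph(\gamma)$ agree on $\Omega_0$ for all $\gamma\in G_K$.

\subsection*{Outline of the paper}
Section \ref{sec:br} shows that homomorphisms over $\Pi_0$ are open and respect the primes over $N$. Section \ref{sec:reg} introduces the characters and their regulator matrices. Section \ref{sec:char} contains the two transcendence arguments, and Section \ref{sec:anab} deduces the theorems.

\section{Brauer classes and primes at the boundary}\label{sec:br}

In this section we assume $\mu_{2p}\subseteq F$.

\subsection{Preliminaries}
Let $L$ be totally imaginary and let $\Sigma$ be a finite set containing the primes over $p\infty$. By \cite{NSW} 8.3.11 the sequence
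\begin{equation}\label{eq:br}
0\to H^2(G_{L,\Sigma},\mup)\to\bigoplus_{v\in\Sigma}\Br(L_v)(p)\xrightarrow{\sum\mathrm{inv}_v}\Q_p/\Z_p
\end{equation}
is exact. For $H\subseteq\Pi$ closed, let $F_{H,x}$ be the union of the completions at $x$ of the number fields in $F_H$. The group $\Br(F_{H,x})(p)$ vanishes if $p^\infty$ divides $[F_{H,x}:F_x]$. Otherwise it is $\Q_p/\Z_p$, and restriction to it from any finite level is surjective.

\begin{lm}\label{lm:hasse}
A class $\alpha\in H^2(H,\mup)$ is zero if its image in $\Br(F_{H,x})$ is zero for all $x$. In particular, it is zero if it restricts to zero on every $H\cap D_x$.
\end{lm}
\begin{proof}
Extend $\alpha$ to an open subgroup containing $H$. For each $x$ there is a smaller open $U_x\supseteq H$ on which the invariant of $\alpha$ at $x$ vanishes. This then holds at all primes of the open set $U_x\cdot x$. The space of primes of $\Omega$ over $T$ is compact, so one open subgroup works for all $x$. Now apply \eqref{eq:br}.
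\end{proof}

\begin{lm}\label{lm:index}
\begin{itemize}
\item[(i)] If $H\subseteq\Pi$ is closed of infinite index and $\dim\Hom(H,\Q_p)<\infty$, then $p^\infty$ divides $(\Pi:H)$.
\item[(ii)] Let $k/\Q_q$ be finite. The image of a homomorphism $G_k\to\Pi$ compatible with $\chi$ has infinite index. In particular, $\Omega$ has infinitely many primes over $p$.
\end{itemize}
\end{lm}
\begin{proof}
(i): By \eqref{eq:rank}, an open $U\supseteq H$ of large index has a non-zero homomorphism to $\Q_p$ which kills $H$.

(ii): If $q\neq p$, then $\Hom(D,\Q_p)$ is one-dimensional for all open $D\subseteq G_k$, and \eqref{eq:rank} gives the claim. Let $q=p$. Let $M\subseteq\Omega$ be the union of the maximal unramified abelian extensions of degree prime to $p$ of the fields $\Q(\mu_{p^n})$. The logarithm of the class number of $\Q(\mu_{p^n})$ is $\gg np^n$, while that of its $p$-part is $O(p^n)$ (\cite{Wa} Theorems 4.20 and 13.13). Hence $A=\Gal(M/\Q(\mup))$ is infinite.

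Suppose that the image $H$ of $G_k$ in $\Gal(M/\Q)$ is open, and let $P\subseteq H$ be the image of wild inertia. The normal subgroups $P$ and $A\cap H$ of $H$ have coprime orders, and $\chi$ embeds $P$ as an open subgroup of $\Z_p^\times$. Thus $P\times(A\cap H)$ is open and abelian. Its fixed field is a number field with an infinite abelian extension of degree prime to $p$ unramified outside $p$. This contradicts class field theory.
\end{proof}

\subsection{Homomorphisms over $\Pi_0$}
Let $\ph\colon G_K\to\Pi$ be over $\Pi_0$. Then $\chi\circ\ph=\chi$ and $\mu_{2p}\subseteq K$.

\begin{prop}\label{prop:open}
The homomorphism $\ph$ is open.
\end{prop}
\begin{proof}
Choose $j$ with $p^j\nmid n_K$. Let $\beta$ be the family of local Brauer classes of $\Q$ with invariant $p^{-j}$ at $p$ and $0$ elsewhere. If $L$ is totally imaginary and $p^j\mid n_L$, then by \eqref{eq:br} the restriction of $\beta$ to $L$ comes from a unique global class $\beta_L$. These classes are compatible with restriction and inflation.

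Suppose $\ph$ is not open. By Lemma \ref{lm:index}(i) its image lies in an open $U$ with $p^j\mid n_{F_U}$. Put $\alpha=\ph^*\beta_{F_U}\in\Br(K)$, and let $w$ be any prime. Lemma \ref{lm:index}, applied to $\Omega_0/\Q(\mu_{2p})$, shows that $D_w$ fixes a totally imaginary number field $k\subseteq\Omega_0$ with $p^j\mid n_k$. Then $\ph(D_w)$ fixes $F_Uk$, over which $\beta_{F_U}$ and $\beta_k$ agree. As $\ph$ is over $\Pi_0$, we get $\alpha|_{D_w}=\beta_k|_{D_w}$, which is the restriction of $\beta$ to $K_w$. So the invariants of $\alpha$ sum to $n_Kp^{-j}\neq0$ in $\Q_p/\Z_p$, contradicting reciprocity.
\end{proof}

Now let $N$ have at least two prime divisors. By the theorem of Chenevier and Clozel (\cite{CC} Theorem 5.1),
\begin{equation}\label{eq:cc} G_{\Q_q}\to\Pi_0\ \text{ is injective for every }q\mid N. \end{equation}
Hence $D_x=G_{F_x}$ for $x\mid N$, and this group embeds into $\Pi_0$.

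\begin{prop}\label{prop:local}
To each $w\mid N$ one can attach a prime $x(w)$ such that
\[ \ph(D_w)\subseteq D_{x(w)},\qquad x(w)|_{\Omega_0}=w|_{\Omega_0},\qquad x(\gamma w)=\ph(\gamma)x(w)\quad(\gamma\in G_K). \]
This assignment is unchanged on passing to open subgroups, and $\ph|_{D_w}$ is the natural inclusion $G_{K_w}\subseteq G_{F_{x(w)}}$ inside $\Pi_0$. Every prime of $F$ over $p$ lies below some $x(w)$.
\end{prop}
\begin{proof}
Put $H=\ph(D_w)$. By \eqref{eq:cc}, $H\cong D_w$, so $H^2(H',\mup)\cong\Q_p/\Z_p$ for all open $H'\subseteq H$. Let $Z$ be the set of $x$ with $\Br(F_{H,x})(p)\neq0$. It is stable under $H$, depends only on an open subgroup of $H$, and is non-empty by Lemma \ref{lm:hasse}.

Suppose $Z$ contains $x\neq y$. Choose $U$ open such that $x,y$ differ on $F_U$ and $F_U$ has a third prime over $T$. By \eqref{eq:br}, $H^2(U,\mup)$ surjects onto the sum of the $p$-primary Brauer groups at $x$ and $y$. So $H^2(H\cap U,\mup)$ surjects onto $(\Q_p/\Z_p)^2$, which is impossible. Thus $Z$ consists of one prime $x=x(w)$. It is fixed by $H$ and depends equivariantly on $w$.

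Suppose $x$ and $w$ differ on a number field $k\subseteq\Omega_0$. Enlarge $k$ so that it is totally imaginary with at least three primes over $p$. By \eqref{eq:br} there are classes in $H^2(\Gal(\Omega_0/k),\mup)$ with invariant $0$ at $x$ and invariant of arbitrarily large order at $w$. By Lemma \ref{lm:hasse} they vanish on $\ph(D_w\cap G_k)$, and hence on $D_w\cap G_k$. This is false once the order is large. Therefore $x$ and $w$ agree on $\Omega_0$, and the description of $\ph|_{D_w}$ follows from \eqref{eq:cc}.

Finally, let $v_1,v_2$ be primes of $F$ over $p$ such that $v_1$ lies below some $x(w)$ and $v_2$ does not. Let $\alpha\in H^2(\Pi,\mup)$ have invariants $p^{-j}$ at $v_1$, $-p^{-j}$ at $v_2$, and $0$ elsewhere. The invariants of $\ph^*\alpha$ at the primes over $p$ sum to $mp^{-j}$, where $m>0$ is a sum of local degrees independent of $j$. For $w\nmid p$, the pro-$p$ subgroups of $\ph(D_w)$ are metabelian. So for $x\mid p$ the group $\ph(D_w)\cap D_x$ contains no open subgroup of wild inertia, and its index in $D_x$ is divisible by $p^\infty$. By Lemma \ref{lm:hasse}, $\alpha$ vanishes on $\ph(D_w)$. For large $j$ this contradicts reciprocity in $K$.
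\end{proof}

\section{Regulator matrices in $\Z_p^d$-towers}\label{sec:reg}

\subsection{Additive characters}
Let $\cA=\bigcup_L\cA(L)$, the union being formed along the injective restriction maps. The group $G_\Q$ acts by $(ga)(h)=a(g^{-1}hg)$, and $\cA^{G_L}=\cA(L)$. Write $\Fix(\cB)$ for the pointwise stabilizer in $G_\Q$ of a subset $\cB\subseteq\cA$.

If $L$ is totally imaginary, then $\Fix(\cA(L))=G_L$, because by \eqref{eq:rank} a proper subfield has fewer characters. Thus $\cA_\Omega:=\bigcup_U\cA(F_U)$ satisfies $\Fix(\cA_\Omega)=G_\Omega$. In particular, $\Pi$ has trivial center. An open homomorphism $\ph\colon G_K\to\Pi$ induces an injection $\ph^*\colon\cA_\Omega\to\cA$ with
\begin{equation}\label{eq:equiv} \gamma\,\ph^*a=\ph^*(\ph(\gamma)a)\qquad(\gamma\in G_K). \end{equation}

\begin{lm}\label{lm:ext}
Let $\ph$ be surjective. There are a subfield $K_0\subseteq K$ and an extension $\ph_0\colon G_{K_0}\to\Pi$ of $\ph$ such that $\Fix(\ph^*\cB)=\ker\ph_0$ for every subspace $\cB\subseteq\cA_\Omega$ of finite codimension. Moreover, $\Fix(\cB)=G_\Omega$ for all such $\cB$.
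\end{lm}
\begin{proof}
Let $\mathcal N$ be the union of the groups $\Fix(\ph^*\cB)$. It is a subgroup normalized by $G_K$. Suppose that $\ph(\mathcal N\cap G_K)$ has three distinct elements. For small open normal $U$, their common fixed space in $\cA(F_U)$ has dimension at most $n_{F_U}/3$ by \eqref{eq:rank}. But it has bounded codimension in a space of dimension $>n_{F_U}/2$, a contradiction. So the normal subgroup $\ph(\mathcal N\cap G_K)$ has order at most $2$. It is therefore central, hence trivial, and $\mathcal N\cap G_K=\ker\ph$.

The group $\mathcal NG_K$ contains $G_K$, so it equals $G_{K_0}$ for some $K_0\subseteq K$. Its normal subgroup $\mathcal N$ is closed, being a finite union of cosets of $\ker\ph$, and $G_{K_0}/\mathcal N\cong\Pi$. This defines $\ph_0$. By \eqref{eq:equiv} for $\ph_0$, the group $\mathcal N$ fixes all of $\ph^*\cA_\Omega$, which proves the first claim. For the projection $G_F\to\Pi$ it gives $\Fix(\cB)=\Fix(\cA_\Omega)=G_\Omega$.
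\end{proof}

Call $\ph$ \emph{maximal} if it is surjective and $K_0=K$. The extension $\ph_0$ is maximal.

\begin{lm}\label{lm:geo}
An open $\ph$ is geometric if and only if $\ph^*$ agrees with some $g\in G_\Q$ on a subspace $\cB\subseteq\cA_\Omega$ of finite codimension. The embedding $\iota$ is then unique.
\end{lm}
\begin{proof}
If $\iota$ induces $\ph$ and $g$ extends $\iota$, then $\ph^*=g$ on $\cA_\Omega$. This determines $gG_\Omega$, and so $\iota$. Conversely, let $\ph^*=g$ on $\cB$. Let $\gamma\in G_K$ and lift $\ph(\gamma)$ to $\tilde\gamma\in G_F$. By \eqref{eq:equiv}, $\tilde\gamma^{-1}g^{-1}\gamma g$ fixes $\cB\cap\ph(\gamma)^{-1}\cB$, so it lies in $G_\Omega$. Thus $\iota=g|_\Omega$ induces $\ph$.
\end{proof}

To prove that $\ph$ is geometric we may therefore replace $\Pi$ by the image of $\ph$, and $\ph$ by $\ph_0$. We may also \emph{shrink} $\Pi$, that is, replace $\ph$ by $G_{K_U}\to U$. Shrinking preserves maximality.

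\subsection{Characters of the tower}
Fix $\cB\subseteq\cA_\Omega$ of finite codimension. For $U$ open, put $\cB^U=\cB\cap\cA(F_U)$. Let $\pi\colon U\to\Gamma_U\cong\Z_p^d$ be the quotient with $\Hom(\Gamma_U,\Q_p)=\cB^U$. A property holds for \emph{almost all} finite order characters $\xi$ of $\Gamma_U$ if it fails for only $o(p^{md})$ of those with $\xi^{p^m}=1$, as $m\to\infty$. For instance, almost all $\xi$ are non-trivial on a given non-zero subgroup.

For a finite order character $\xi$ of $G_L$, we realize the induced representation as
\[ I_L(\xi)=\{c\colon G_\Q\to\Qb\ :\ c(\sigma h)=\xi(h)^{-1}c(\sigma)\text{ for }h\in G_L\}, \]
with $G_\Q$ acting by left translation.

\begin{prop}\label{prop:chars}
Let $\ph$ be maximal and not geometric. There are arbitrarily small open $U$ such that, for almost all characters $\xi$ of $\Gamma_U$, the representations $I_{F_U}(\xi)$ and $I_{K_U}(\xi\circ\ph)$ are irreducible and not isomorphic. If $\cB=\cA_\Omega$, every sufficiently small $U$ has this property.
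\end{prop}
\begin{proof}
The closed sets $\{g\in G_\Q:\ph^*=g\text{ on }\cB^U\}$ decrease with $U$ and have empty intersection by Lemma \ref{lm:geo}. So they are empty for all $U$ inside some open $U_1$, which we may take arbitrarily small. By Lemma \ref{lm:ext} and compactness, small $U$ satisfy $\Fix(\cB^U)\subseteq G_{F_{U_1}}$ and $\Fix(\ph^*\cB^U)\subseteq G_K$. Replace $U$ by the pointwise stabilizer of $\cB^U$ in $\Pi$. This lies in $U_1$ and leaves $\cB^U$ unchanged. If $\cB=\cA_\Omega$ and $F_U$ is totally imaginary, it is $U$ itself. Now
\[ \Fix(\cB^U)=G_{F_U},\qquad\Fix(\ph^*\cB^U)=G_{K_U}. \]
Let $M/\Q$ be finite Galois and contain $F_U$ and $K_U$. By the above, the following finitely many homomorphisms $G_M\to\Gamma_U$ are non-zero:
\begin{align*}
h&\mapsto\pi(h)-\pi(g^{-1}hg)&&(g\notin G_{F_U}),\\
h&\mapsto\pi\ph(h)-\pi\ph(g^{-1}hg)&&(g\notin G_{K_U}),\\
h&\mapsto\pi\ph(h)-\pi(g^{-1}hg)&&(g\in G_\Q).
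\end{align*}
Almost all $\xi$ are non-trivial on each image. For such $\xi$, the first two lines give irreducibility by Mackey's criterion. The third shows that $\xi\circ\ph|_{G_M}$ does not occur in $I_{F_U}(\xi)|_{G_M}$.
\end{proof}

\subsection{Regulator matrices}
An element $\sigma\in G_\Q$ is an embedding $\Qb\to C$. It defines a prime $w_\sigma\mid p$ and a map $s_\sigma\colon G_{\Q_p}\to G_\Q$, $\delta\mapsto\sigma^{-1}\delta\sigma$. For $a\in\cA(L)\otimes C$ there is a unique function $c_a$ on $G_\Q/G_L$ with
\begin{equation}\label{eq:rec}
a(\mathrm{rec}(y))=\sum_{\sigma\in G_\Q/G_L}c_a(\sigma)\log(\sigma y)\qquad\text{for }y\in(\mathcal O_L\otimes\Z_p)^\times.
\end{equation}
By global class field theory, $a\mapsto c_a$ is injective, and its image consists of the functions for which the sum vanishes on $\mathcal O_L^\times$. By functoriality of the local reciprocity map, $c_a$ does not depend on $L$, one has $c_{ga}(\sigma)=c_a(\sigma g)$, and
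\begin{equation}\label{eq:germ}
c_a(\sigma)\text{ is a fixed linear function of the germ at $1$ of }a\circ s_\sigma.
\end{equation}

Let $\cE=\overline\Z^\times\otimes\Qb$, with $G_\Q$ acting on the first factor. Extend $\log$ to a $\Qb$-linear map $\cE\to C$. Let $\xi\neq1$ be a finite order character of $G_L$ which is trivial on complex conjugations. By Frobenius reciprocity and the Dirichlet--Herbrand unit theorem, $\Hom_{G_\Q}(I_L(\xi),\cE)$ has dimension $r_1(L)+r_2(L)\geq n_L/2$. Choose a basis $(f_i)$ of this space and a basis $(e_k)$ of $I_L(\xi)$. The \emph{regulator matrix} is
\[ M_L(\xi)=\bigl(\log f_i(e_k)\bigr)_{i,k}. \]

\begin{lm}\label{lm:ker}
Restriction to $\ker\xi$, followed by $a\mapsto c_a$, identifies $H^1(G_L,\xi)$ with $\ker M_L(\xi)\subseteq I_L(\xi)\otimes C$.
\end{lm}
\begin{proof}
Restriction identifies $H^1(G_L,\xi)$ with the space of $a\in\cA\otimes C$ such that $ha=\xi(h)^{-1}a$ for $h\in G_L$. This condition says that $c_a\in I_L(\xi)\otimes C$. For a large finite Galois extension $M/\Q$, view $I_L(\xi)$ as a left ideal of $\Qb[\Gal(M/\Q)]$. By semisimplicity, $\Hom_{G_\Q}(I_L(\xi),\cE)$ is spanned by the maps $c\mapsto\sum_\sigma c(\sigma)\,\sigma u$ with $u\in\mathcal O_M^\times$. So $\ker M_L(\xi)$ is cut out by the same equations as the image of $a\mapsto c_a$.
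\end{proof}

The proof also shows that $H^1(\Pi,\xi)=H^1(G_F,\xi)$ for characters $\xi$ of $\Pi$.

For a prime $\ell\neq p$, put $\cE'=\overline\Z[1/\ell]^\times\otimes\Qb$. If $V_1,\dots,V_s$ are pairwise non-isomorphic irreducible representations, Schur's lemma gives an injection
\begin{equation}\label{eq:schur}
\textstyle\bigoplus_iV_i\otimes\Hom_{G_\Q}(V_i,\cE')\hookrightarrow\cE'.
\end{equation}
The following is the only transcendence input for Theorem \ref{thm:main}.

\begin{thm}[Baker--Brumer \cite{Br}; Waldschmidt--Roy, \cite{Ro} Corollary 1; see \cite{Ma} Section 2]\label{thm:roy}
The map $\log\colon\cE'\to C$ is injective. An $m\times n$ matrix whose $mn$ entries are $\Qb$-linearly independent elements of $\log\cE'$ has rank at least $mn/(m+n)$.
\end{thm}

\section{Characterization of geometric homomorphisms}\label{sec:char}

Given $\xi$, we abbreviate $I_F=I_F(\xi)$ and $I_K=I_K(\xi\circ\ph)$, and likewise $M_F$ and $M_K$.

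\subsection{Two invertible primes}

\begin{thm}\label{thm:two}
Let $N$ be divisible by two primes $p\neq\ell$. Every homomorphism $\ph\colon G_K\to\Pi$ over $\Pi_0$ is geometric.
\end{thm}
\begin{proof}
Proposition \ref{prop:open}, applied after adjoining $\mu_{2p}$, shows that $\ph$ is open. We may assume it is surjective. Since $\ph^*$ is the identity on $\cA_{\Omega_0}$, we have $\ker\ph_0\subseteq\Fix(\cA_{\Omega_0})=G_{\Omega_0}$. Hence $\ph_0$ is again over $\Pi_0$. So we may assume that $\ph$ is maximal and $\mu_{2p}\subseteq F$. Suppose that $\ph$ is not geometric.

Fix $w_0\mid\ell$ and put $x_0=x(w_0)$. Let $\cB$ consist of the elements of $\cA_\Omega$ which vanish on an open subgroup of $D_{x_0}$. As $\ell\neq p$, it has codimension one. After shrinking $\Pi$, Proposition \ref{prop:chars} gives a character $\xi\neq1$ of $\Pi$, trivial on $D_{x_0}$, such that $I_F$ and $I_K$ are irreducible and not isomorphic. We will find too many equations for $\ker M_F$.

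\emph{Equations from the units over $K$.} For $\sigma\in G_\Q$, let $\sigma'\colon\Omega\to C$ be the embedding which induces $x(w_\sigma)$ and agrees with $\sigma$ on $\Omega_0$. It exists and is unique: $G_{\Q_p}$ acts transitively on the embeddings of $\Omega$ inducing $x(w_\sigma)$, and by \eqref{eq:cc} simply transitively on the embeddings of $\Omega_0$ inducing $w_\sigma$. Uniqueness gives
\[ (\delta\sigma\gamma)'=\delta\,\sigma'\ph(\gamma)\qquad(\delta\in G_{\Q_p},\ \gamma\in G_K). \]
Hence $(jc)(\sigma)=c(\sigma')$ defines a $\Qb$-linear map $j\colon I_F\to I_K$. By the last claim of Proposition \ref{prop:local}, every embedding $F\to C$ is of the form $\sigma'|_F$. So $j$ is injective and $n_K\geq n_F$.

The maps $\ph\circ s_\sigma$ and $s_{\sigma'}$ agree near $1$, as both take values in $D_{x(w_\sigma)}$ and have the same projection to $\Pi_0$. By \eqref{eq:germ}, $c_{\ph^*a}(\sigma)=c_a(\sigma')$ for $a\in\cA_\Omega\otimes C$. By Lemma \ref{lm:ker},
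\begin{equation}\label{eq:units} M_K\,jc=0\qquad\text{for }c\in\ker M_F. \end{equation}

\emph{One equation from Frobenius.} Let $F'/F$ and $K'/K$ be the cyclic extensions cut out by $\xi$ and $\xi\circ\ph$. Let $\mathfrak q$ be the prime of $K'$ below $w_0$, and $\mathfrak r$ the prime of $F'$ below $x_0$. By Proposition \ref{prop:local}, $\ph$ maps $\Frob_{\mathfrak q}$ to $\Frob_{\mathfrak r}^t$ modulo inertia, for some integer $t\geq1$. Choose $h\geq1$ with $\mathfrak q^h=(\alpha)$ and $\mathfrak r^{th}=(\beta)$. Define equivariant maps $u\colon I_K\to\cE'$ and $v\colon I_F\to\cE'$ by
\[ u(c)=\sum_{\sigma\in G_\Q/G_{K'}}c(\sigma)\,\sigma\alpha,\qquad v(c)=\sum_{\sigma\in G_\Q/G_{F'}}c(\sigma)\,\sigma\beta. \]
Let $c=c_a\in\ker M_F$. The reciprocity law for $\alpha$ and $\beta$, together with \eqref{eq:rec}, gives
\begin{equation}\label{eq:frob}
\log u(jc)=-h\,(\ph^*a)(\Frob_{\mathfrak q})=-th\,a(\Frob_{\mathfrak r})=\log v(c).
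\end{equation}
The map $u$ does not take values in $\cE$. Indeed, $\xi\circ\ph$ is trivial on $D_{w_0}$, so the conjugates of $\mathfrak q$ over $K$ are distinct. If $c$ is supported on $G_K$ and $c(1)=1$, then $u(c)$ has valuation $h$ at $\mathfrak q$.

\emph{Conclusion.} Let $(f_i)$ and $(g_i)$ be bases of $\Hom_{G_\Q}(I_F,\cE)$ and $\Hom_{G_\Q}(I_K,\cE)$. Form the matrix with one column for each basis vector $e$ of $I_F$, whose entries in that column are the logarithms of
\[ f_i(e),\qquad g_i(je),\qquad u(je)-v(e). \]
All these elements of $\cE'$ are linearly independent. To see this, project a linear relation to the $I_K$-isotypic part. As $u$ and the $g_i$ are linearly independent and $j$ is injective, \eqref{eq:schur} shows that the coefficients of the last two kinds vanish. Then \eqref{eq:schur} for $I_F$ disposes of the rest.

The matrix has $n_F$ columns and $n_F/2+n_K/2+1>n_F$ rows. By Theorem \ref{thm:roy} its rank exceeds $n_F/2$. But by \eqref{eq:units} and \eqref{eq:frob} it annihilates $\ker M_F$, which has dimension at least $n_F/2$. This is a contradiction.
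\end{proof}

\subsection{One invertible prime}
Now we have no description of $\ph$ on decomposition subgroups. The following inequality replaces it. Take $\cB=\cA_\Omega$ and $\Gamma=\Gamma_\Pi\cong\Z_p^d$. For $w\mid p$ and a finite order character $\xi$ of $\Gamma$, put
\[ H_w=\ph(D_w),\qquad W_w=H^1(H_w,\xi),\qquad W_w^0=\ker\Bigl(W_w\to\prod_xH^1(H_w\cap D_x,\xi)\Bigr). \]

\begin{lm}\label{lm:iso}
Assume $\mu_{2p}\subseteq F$ and $\chi\circ\ph=\chi$. Then $\dim W_w^0+\dim W_w\leq[K_w:\Q_p]$ for almost all $\xi$.
\end{lm}
\begin{proof}
The character $\chi$ factors through $\Gamma$ and has infinite order on $H_w$. So we may assume $\xi|_{H_w}\neq1$. Work over a finite extension $E/\Q_p$ containing the values of $\xi$. Let $a\in W_w^0$ and $b\in H^1(H_w,\xi^{-1}\chi)$. The image of $a\cup b$ in $H^2(H_w,(E/\mathcal O_E)(1))$ restricts to zero on all $H_w\cap D_x$. It vanishes by Lemma \ref{lm:hasse}. So the local Tate pairing of the inflations of $a$ and $b$ to $D_w$ lies in $\mathcal O_E$. As $b$ can be scaled, it is zero. Inflation is injective on $H^1$, the pairing is perfect, and $\dim H^1(D_w,\xi\circ\ph)=[K_w:\Q_p]$. Hence
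\[ \dim W_w^0+\dim H^1(H_w,\xi^{-1}\chi)\leq[K_w:\Q_p]. \]

It remains to show $\dim H^1(H_w,\xi^{-1}\chi)\geq\dim W_w$ for almost all $\xi$. Put $\Lambda=\Z_p[[\Gamma]]$, and let $Q$ be the base change to $\Lambda$ of the augmentation ideal of $\Z_p[[H_w]]$. It is finitely generated, because $D_w$ is (\cite{NSW} 7.4.1). For any character $\psi$ of $\Gamma$, the space of cocycles $Z^1(H_w,\psi)$ is $\Hom_\Lambda(Q,\psi)$. Its dimension is at least the rank of $Q$, with equality if $\psi(f)\neq0$, where $f\in\Lambda$ is a suitable non-zero minor of a presentation of $Q$. For both $\xi$ and $\xi^{-1}\chi$ the coboundaries form a line. So it suffices to see that $\xi(f)\neq0$ for almost all $\xi$.

We may assume $p\nmid f$. The number of zeros $\xi$ with $\xi^{p^m}=1$ is the $\Z_p$-rank of $\Z_p[\Gamma/p^m\Gamma]/(f)$. This is at most
\[ \dim\mathbb F_p[[t_1,\dots,t_d]]/(f,t_1^{p^m},\dots,t_d^{p^m})=O(p^{m(d-1)}).\qedhere \]
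\end{proof}

\begin{thm}\label{thm:one}
Assume (WS). A maximal $\ph$ is geometric if one of the following holds:
\begin{itemize}
\item[(a)] for every $w\mid p$, an open subgroup of $H_w$ lies in some $D_x$;
\item[(b)] $\chi\circ\ph=\chi$.
\end{itemize}
\end{thm}
\begin{proof}
Suppose $\ph$ is not geometric. By Lemma \ref{lm:index}(ii), the groups $H_w$ and $D_x$ have infinite index in $\Pi$. So as an open normal $U$ shrinks, the local degrees over $p$ of $K_U$ and $F_U$ are $o(n_{F_U})$. The rank of the image of a decomposition subgroup in $\Gamma_U$ is at most one more than these degrees, whereas $\Gamma_U$ has rank $>n_{F_U}/2$. After shrinking $\Pi$ we may therefore assume:
\begin{itemize}
\item $\mu_{2p}\subseteq F$, and $I_F,I_K$ are irreducible and not isomorphic for almost all $\xi$;
\item the images of all $H_w$ and $D_x$ in $\Gamma\cong\Z_p^d$ have rank at most $e$, where $2e<d$;
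\item in case (a), each $H_w$ lies in some $D_x$, so that $W_w^0=0$.
\end{itemize}

\emph{A linear relation.} From now on $w$ runs through chosen extensions of the primes of $K$ over $p$, and $x$ through chosen extensions of the primes in $T$. Choose representatives of $G_\Q/G_K$ and $G_\Q/G_F$ which induce these chosen primes. Evaluation at them identifies $I_K$ with $\Qb^{n_K}$ and $I_F$ with $\Qb^{n_F}$.

Put $V_x=H^1(D_x,\xi)$. For almost all $\xi$ we have $\xi|_{D_x}\neq1$ for every $x$. Then $\sum_x\dim V_x\leq n_F$ by the local Euler characteristic formula. By \eqref{eq:germ}, the coordinates of $\ph^*z$ and of $z$, for $z\in H^1(\Pi,\xi)$, are obtained from the restrictions of $z$ by linear maps
\begin{equation}\label{eq:coord}
\textstyle\bigoplus_wW_w\to C^{n_K},\qquad\bigoplus_xV_x\to C^{n_F}.
\end{equation}
The component on $W_w$ depends only on $\xi|_{H_w}$, and that on $V_x$ only on $\xi|_{D_x}$.

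For each $w$ and each restriction $\xi|_{H_w}$, choose at most $\dim W_w\leq n_K+1$ pairs $(x,g)$ with $g\in\Pi$, such that $W_w^0$ is the kernel of restriction to the corresponding groups $J=H_w\cap gD_xg^{-1}$. For a chosen pair, let $P\subseteq W_w\oplus V_x$ consist of all $(a,b)$ such that $a|_J$ is the class of $h\mapsto b(g^{-1}hg)$. Consider the tuples $((a_w),(b_x))$ satisfying
\[ (a_w,\xi(g)b_x)\in P\qquad\text{for all $w$ and all pairs $(x,g)$ chosen for $w$}. \]
Let $R\subseteq C^{n_K}\times C^{n_F}$ be their image under \eqref{eq:coord}, and $R_1$ the projection of $R$ to $C^{n_K}$. Inner automorphisms act trivially on $H^1(\Pi,\xi)$, so $(\ph^*z,z)\in R$ for all $z\in H^1(\Pi,\xi)$.

If all $b_x$ vanish, then $a_w\in W_w^0$. Thus $\dim R\leq n_F+\sum_w\dim W_w^0$. Also $\dim R_1\leq n_K-\sum_w\dim W_w^0$, trivially in case (a) and by Lemma \ref{lm:iso} in case (b). Hence for almost all $\xi$,
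\begin{equation}\label{eq:dim} \dim R+\dim R_1\leq n_K+n_F. \end{equation}

\emph{Counting parameters.} Consider the $p^{md}$ characters with $\xi^{p^m}=1$. They give only $O(p^{2em})$ different pairs $(\xi|_{H_w},\xi|_{D_x})$. Choose bases of $W_w$ and $V_x$ depending only on these restrictions. For each such pair, the relevant components of \eqref{eq:coord} and the spaces $P$ are described by a bounded number of elements of $C$. The numbers $\xi(g)$ are algebraic. So all the spaces $R$ are defined over one field $k_m$ with $\Qb\subseteq k_m\subseteq C$, of transcendence degree $O(p^{2em})$.

Take one regulator matrix for each isomorphism class of irreducible representations among the $I_F$ and $I_K$ attached to these characters. By \eqref{eq:schur} and (WS), all their entries together are algebraically independent over $\Qb$. After discarding $O(p^{2em})$ of the matrices, the remaining entries are algebraically independent over $k_m$. By Frobenius reciprocity, each class arises from at most $n_K+n_F$ characters. As $2e<d$, for large $m$ there is a character $\xi$ which satisfies \eqref{eq:dim} and for which the entries of $M_K$ and $M_F$ together are algebraically independent over $k_m$. Fix it.

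\emph{Conclusion.} The matrix $M_K$ has at least $n_K/2$ rows and is generic over $k_m$. Therefore
\[ \dim(R_1\cap\ker M_K)\leq\max(0,\dim R_1-n_K/2). \]
This intersection contains $\ph^*H^1(\Pi,\xi)$, which has dimension $n_F/2$ by Lemma \ref{lm:ker}. So $\dim R_1\geq(n_K+n_F)/2$. By \eqref{eq:dim}, equality holds and $\dim R=\dim R_1$. It follows that $R$ is the graph of a linear map $r\colon R_1\to C^{n_F}$ defined over $k_m$, and that $R_1\cap\ker M_K=\ph^*H^1(\Pi,\xi)$. Consequently
\[ \ker M_F=r(R_1\cap\ker M_K). \]
This non-zero space is defined over the field generated by $k_m$ and the entries of $M_K$. But the entries of $M_F$ are algebraically independent over that field, a contradiction.
\end{proof}

\section{Anabelian geometry}\label{sec:anab}

\begin{proof}[Proof of Theorem \ref{thm:ws} (i)--(iv)]
We may assume that $\ph$ is surjective. It suffices to check that Theorem \ref{thm:one} applies to $\ph_0$. In case (i), $\ph_0$ satisfies (a). In the other cases we verify (b).

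(ii): Let $\kappa$ be the representation in $\Z_p\rtimes\Z_p^\times$ given by the action on $\Q(\mup,p^{1/p^\infty})$. It has open image. For $g\in\ker\ph_0$ and $h\in G_K$ near $1$ we have
\[ \kappa(ghg^{-1})=\kappa(\ph(ghg^{-1}))=\kappa(\ph(h))=\kappa(h). \]
Open subgroups of $\Z_p\rtimes\Z_p^\times$ have trivial centralizer, so $\kappa(g)=1$ and $\chi(g)=1$. As $G_{K_0}=\ker\ph_0\cdot G_K$, this gives (b).

(iii): The character $\chi/(\chi\circ\ph_0)\colon G_{K_0}\to\Z_p^\times$ is trivial on $G_K$. It cuts out a cyclic extension of $K_0$ inside $K$ of degree dividing $\sharp\mu(\Q_p)$. By assumption it is trivial.

(iv): Here $\ph^*\cA_\Omega=\cA_{K_S}$, whose pointwise stabilizer $G_{K_S}$ lies in $G_K$. So $\ph_0=\ph$.
\end{proof}

To treat sources of higher dimension we need one more lemma.

\begin{lm}\label{lm:normal}
A topologically finitely generated closed normal subgroup $\Delta\subseteq\Pi$ of infinite index is trivial.
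\end{lm}
\begin{proof}
If $\sharp\Delta\leq2$, then $\Delta$ is central and hence trivial. Otherwise choose an open normal $V$ with $F_V$ totally imaginary and $(\Delta:\Delta\cap V)\geq3$. Let $U$ be open with $\Delta\subseteq U\subseteq\Delta V$. Then $U\cap V$ has index at least $3$ in $U$ and is an extension of $U/\Delta$ by $\Delta\cap V$. By \eqref{eq:rank},
\[ \tfrac32n_{F_U}\leq\dim\Hom(U\cap V,\Q_p)\leq n_{F_U}+\dim\Hom(\Delta\cap V,\Q_p). \]
This fails when $U$ has large index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and of the last claim of Theorem \ref{thm:ws}]
Write $Y=\Spec\mathcal O_{F,T}$. Let $K$ be the algebraic closure of $\Q$ in the function field of $X$. As $X$ is normal, it is an $\mathcal O_K$-scheme and $\pi_1(X_\Q)\to\pi_1(X)$ is surjective. The kernel of the surjection $\pi_1(X_\Q)\to G_K$ is topologically finitely generated.

Let $\Phi\colon\pi_1(X)\to\Pi$ commute with the projections to $\Pi_0$ up to conjugation. Changing the identification of $\overline K$ with $\Qb$, we may assume that it commutes exactly. Applying Proposition \ref{prop:open} to a closed point of $X_\Q$, after adjoining $\mu_{2p}$, we see that $\Phi$ is open. The image of the geometric fundamental group is finitely generated, is normal in the image of $\Phi$, and lies in $\ker\chi$. By Lemma \ref{lm:normal} it is trivial.

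So $\Phi$ induces a homomorphism $\ph\colon G_K\to\Pi$ over $\Pi_0$. It is induced by an embedding $\iota$: this is Theorem \ref{thm:two} if $N$ has two prime divisors, and Theorem \ref{thm:ws}(ii) if $N=p$ and (WS) holds. We have $\iota(F)\subseteq K$, and so obtain a morphism $X\to\Spec\mathcal O_F$.

Its image avoids $T$. Indeed, the generic point of a component of the fiber over $v\in T$ would give a discrete valuation of the function field of $X$ extending $v$. Since $\Phi$ is defined on $\pi_1(X)$, this valuation is unramified in the constant field extension by $K\iota(\Omega)$. Then $v$ would have finite ramification index in $\Omega$. But $\Omega$ contains all $p$-power roots of a $T$-unit with non-zero valuation at $v$.

We thus get a morphism $X\to Y$, and it induces $\Phi$. This proves surjectivity. Finally, suppose two morphisms induce conjugate homomorphisms. Extend the two embeddings $F\to K$ to $\Omega$. By the uniqueness in Lemma \ref{lm:geo}, the extensions differ by an element of $\Pi$. So they agree on $F$, and the morphisms are equal.
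\end{proof}

\end{document}
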